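\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\bdy}{\partial}
\newcommand{\from}{\colon}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\bad}{bad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newtheorem*{ThmMain}{Theorem~\ref{Thm:Main}}
\newtheorem*{ThmShell}{Theorem~\ref{Thm:Shell}}
\newtheorem*{ThmLinear}{Theorem~\ref{Thm:Linear}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{The curve complex outside a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

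\begin{abstract}
Let $S$ be a compact orientable surface of complexity at least two.
Then the complement of any ball in the curve complex of $S$ has the
homotopy type of the curve complex itself: an infinite wedge of
spheres of Harer's dimension.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S = S_{g,b}$ is a compact, connected, orientable surface
with genus $g$ and $b$ boundary circles, whose {\em complexity}
$\zeta(S) = 3g-3+b$ is at least two.  A {\em curve} is an isotopy
class of simple closed curves that bound no disk and are not parallel
to $\bdy S$.  The {\em curve complex} $\calC(S)$ has one simplex for
each finite set of pairwise disjoint curves.  Write $d_S$ for distance
in its one-skeleton.  Masur and Minsky~\cite{MM99} proved that this
metric is Gromov hyperbolic.  Harer~\cite{Harer} proved that
$\calC(S)$ is homotopy equivalent to a wedge of spheres of dimension
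\[
m(S) = \begin{cases}
b-4 & \text{if } g = 0,\\
2g-2 & \text{if } b = 0,\\
2g+b-3 & \text{otherwise.}
\end{cases}
\]

Let $B(\omega,r)$ be the set of curves at distance at most $r$ from
the curve $\omega$.  If $K$ is a simplicial complex and $B$ is a set
of vertices, then $K \setminus B$ is the full subcomplex of $K$ on the
remaining vertices.  Our main result is:

\begin{ThmMain}
Suppose that $\zeta(S) \geq 2$.  For every curve $\omega$ and every
integer $r \geq 0$, the complex $\calC(S) \setminus B(\omega,r)$ is
homotopy equivalent to a wedge of countably infinitely many spheres of
dimension $m(S)$.
\end{ThmMain}

So the complement of a ball is $(m(S)-1)$--connected and is not
$m(S)$--connected.  Schleimer~\cite{Schleimer} showed that it is
connected when $S = S_{g,1}$ with $g \geq 2$.  Rafi and
Schleimer~\cite[Proposition~4.1]{RS} extended this to all $S$, using a
theorem of Gabai~\cite{Gabai09}.  Wright~\cite{Wright} showed that
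even the metric spheres are connected when $\zeta(S) \geq 4$, and
Heinonen, Klein-Seetharaman and Sun~\cite{HKS} lowered this to
$\zeta(S) \geq 3$.  The only result in higher degree that we know of
is due to Cao and Prakash~\cite{CP}.  They show, for
$\zeta(S) \geq 10$, that an embedded loop in the sphere of radius $r$
bounds an embedded disk in $B(\omega, r+Q) \setminus B(\omega, r-3)$,
where $Q$ depends only on $S$.

We give two applications.  Let $\calC[r,s]$ be the {\em shell} spanned
by the curves $\alpha$ with $r \leq d_S(\omega,\alpha) \leq s$.

\begin{ThmShell}
There is a constant $Q = Q(S)$ so that, for all $0 \leq r \leq s$ and
$k \leq m(S)-1$, every map of a $k$--sphere into $\calC[r,s]$ is
null-homotopic in $\calC[r,s+Q]$.
\end{ThmShell}

This gives the higher connectivity that Cao and Prakash expected,
except that we do not try to embed the disks.  A metric space is {\em
linearly $n$--connected} if there is a constant $L$ so that, for
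$k \leq n$, every map $\psi$ of the $k$--sphere extends to a map of
the ball whose image has diameter at most $L \cdot \diam \psi(S^k)$.

\begin{ThmLinear}
The Gromov boundary $\bdy\calC(S)$, with any visual metric, is
linearly $(m(S)-1)$--connected.
\end{ThmLinear}

Degree zero is due to Wright~\cite{Wright}.  Degree one was
conjectured in~\cite{CP} for $\zeta(S) \geq 10$; we obtain it for
$\zeta(S) \geq 3$.  Wright conjectured linear connectivity through
degree $\zeta(S)-2$.  Theorem~\ref{Thm:Linear} proves this when
$g \leq 1$ and when $S = S_{2,0}$, since then $m(S) = \zeta(S)-1$.
For the other surfaces we do not settle the following.

\begin{question}
Is $\bdy\calC(S)$ linearly $(\zeta(S)-2)$--connected?
\end{question}

\subsection*{Sources of the ideas}

Moving away from $\omega$ by means of subsurface projections is the
method of~\cite{Schleimer}, \cite{Wright} and~\cite{CP}.  We organize
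it as a ``bad simplex'' argument in the style of Hatcher and
Vogtmann~\cite{HV}.  Deducing connectivity outside a ball from
connectivity of the boundary follows~\cite{RS}; the input here is
Gabai's later theorem~\cite{Gabai14}.  Pushing spheres and disks out
to a Gromov boundary goes back to Bestvina and Mess~\cite{BMess}.
Lemma~\ref{Lem:Upper} adapts a standard argument about Leray
complexes; see~\cite{KM}.  The use of Dehn twists in
Section~\ref{Sec:Applications} should be compared with Wright's
treatment of the five-holed sphere.

\section{Notation and known results}

Our induction needs disconnected surfaces.  So let $F$ be a compact
orientable surface, each of whose components has negative Euler
characteristic.  Fix a hyperbolic metric with geodesic boundary and
identify curves with their geodesic representatives.  Two curves {\em
cross} if they meet transversely.  The simplices of $\calC(F)$ are the
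sets of pairwise disjoint curves, and we count the empty set as a
simplex.  Thus $\calC(F)$ is the join of the complexes $\calC(Y)$, as
$Y$ ranges over the components of $F$.  Define
\[
\zeta(F) = \sum_Y \zeta(Y), \qquad m(F) + 1 = \sum_Y (m(Y)+1).
\]
If $Y$ is a pair of pants then $\calC(Y)$ is empty and $m(Y) = -1$.
If $\zeta(Y) = 1$ then $\calC(Y)$ is a discrete set and $m(Y) = 0$.
In that case we keep the discrete topology, but we measure $d_Y$ in
the Farey graph.  The metric $d_Y$ is unbounded whenever
$\zeta(Y) \geq 1$~\cite{MM99}.  By convention, $(-1)$--connected means
non-empty, and every space is $k$--connected for $k \leq -2$.

\begin{theorem}[Harer~\cite{Harer}, Ivanov--Ji~\cite{IJ}]
\label{Thm:Harer}
If $Y$ is connected and $\zeta(Y) \geq 1$, then $\calC(Y)$ is homotopy
equivalent to a wedge of countably infinitely many $m(Y)$--spheres.
\qed
\end{theorem}

Ivanov and Ji prove that the wedge is infinite.  They write out the
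closed case; the others follow from Harer's description of the effect
of adding a boundary component.

For a simplex $\sigma$, let $F_\sigma$ be the result of cutting $F$
along $\sigma$.  The link of $\sigma$ in $\calC(F)$ is
$\calC(F_\sigma)$, and $\zeta(F_\sigma) = \zeta(F) - |\sigma|$.  We
identify the components of $F_\sigma$ with those of
$F \setminus \sigma$.

\begin{lemma}
\label{Lem:Count}
For every simplex $\sigma$ we have
$m(F) - |\sigma| \leq m(F_\sigma) \leq m(F)$.
\end{lemma}

\begin{proof}
It suffices to cut a connected surface $Y$ along one curve.  We have
$m(Y)+1 = -\chi(Y) + \epsilon$, where $\epsilon$ is $1$ if $Y$ is
closed, $-1$ if $Y$ is planar, and $0$ otherwise.  Cutting preserves
$\chi$.  A closed surface yields non-planar pieces with boundary, a
planar surface yields two planar pieces, and any other surface yields
at most one planar piece.  So the sum of the $\epsilon$ drops by zero
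or one.
\end{proof}

Suppose that $Y$ is connected and that $X$ is a component of
$Y_\sigma$ with $\zeta(X) \geq 1$.  A curve {\em cuts} $X$ if it meets
the open set $X \subset Y \setminus \sigma$.  Such a curve $\alpha$
has a {\em subsurface projection} $\pi_X(\alpha)$, a non-empty set of
curves of $X$ obtained by surgery on the arcs of $\alpha \cap X$.  It
is $\{\alpha\}$ if $\alpha \subset X$.  Put
$d_X(\alpha,\alpha') = \diam_X(\pi_X(\alpha) \cup \pi_X(\alpha'))$.
There is also an annular distance $d_\beta$ between curves that cross
a given curve $\beta$.  We need only the following facts
from~\cite[Section~2]{MM00}.

\begin{lemma}
\label{Lem:Lipschitz}
There is a constant $M$ with the following property.  Suppose that
$\alpha$ and $\alpha'$ are disjoint or equal.  If both cut $X$ then
$d_X(\alpha,\alpha') \leq M$, and if both cross $\beta$ then
$d_\beta(\alpha,\alpha') \leq M$.  Also, if $\omega$ and $\alpha$
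cross $\beta$, and $T$ is the Dehn twist about $\beta$, then
$d_\beta(\omega, T^n\alpha) \to \infty$ as $n \to \infty$. \qed
\end{lemma}

We turn to the boundary of $\calC(S)$.  When measuring distances, we
replace a point of $\calC(S)$ by a chosen vertex of the smallest
simplex containing it.  The letter $c$ denotes a constant that depends
only on $S$ and may grow from one appearance to the next.  Let
$(x \cdot y)$ be the Gromov product based at $\omega$, extended to
$\bdy\calC(S)$.  The following facts are standard~\cite{Vaisala}.
\begin{itemize}
\item[(G1)] We have
$(x \cdot z) \geq \min\{(x \cdot y), (y \cdot z)\} - c$.  If $x$ is a
curve then $d_S(\omega,x) \geq (x \cdot y)$.
\item[(G2)] If $z$ lies on a geodesic between the curves $x$ and $y$,
then $(z \cdot x) \geq (x \cdot y)$.
\item[(G3)] For small $a > 0$, the function
$\varrho_a(x,y) = e^{-a(x \cdot y)}$ satisfies
$\varrho_a(x_0,x_n) \leq c \sum_i \varrho_a(x_{i-1},x_i)$ for every
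finite sequence $x_0, \ldots, x_n$.
\end{itemize}
A {\em visual metric} is a metric on $\bdy\calC(S)$ that agrees with
some $\varrho_a$ up to a bounded factor.

\begin{lemma}
\label{Lem:Limit}
Let $P$ be a finite complex.  Suppose that the maps
$f_r \from P \to \calC(S)$, for $r \geq r_0$, satisfy
$(f_r(x) \cdot f_{r+1}(x)) \geq r - c$ for all $x$.  Then there is a
continuous map $f_\infty \from P \to \bdy\calC(S)$ with
$(f_r(x) \cdot f_\infty(x)) \geq r - c$ for all $x$ and all
$r \geq r_0$.
\end{lemma}

\begin{proof}
Summing a geometric series in (G3) gives
$(f_r(x) \cdot f_t(x)) \geq r-c$ for all $t > r$.  So the sequence
$f_r(x)$ converges to a boundary point $f_\infty(x)$, and the
estimate holds.  Fix $r$ and $x$.  For $y$ near $x$ we have
$d_S(f_r(x), f_r(y)) \leq 1$, and so
$(f_\infty(x) \cdot f_\infty(y)) \geq r-c$ by (G1).  This proves
continuity.
\end{proof}

Klarreich~\cite{Klarreich} identified $\bdy\calC(S)$ with the space of
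ending laminations.  So the main theorem of~\cite{Gabai14} reads:

\begin{theorem}[Gabai]
\label{Thm:Gabai}
If $\zeta(S) \geq 2$ then $\bdy\calC(S)$ is $(\zeta(S)-2)$--connected
and locally $(\zeta(S)-2)$--connected. \qed
\end{theorem}

Note that $1 \leq m(S) \leq \zeta(S)-1$.  So Gabai's theorem applies
to all spheres of dimension at most $m(S)-1$.

\section{Getting past the dead ends}

The proof of Theorem~\ref{Thm:Main} uses two tools.  The first is a
way of passing from the complement of one ball to the complement of
the next.  We cannot simply delete a metric sphere and examine the
outward links, because these may be empty: the curve complex has dead
ends~\cite{BMen}.  Instead we delete simplices in a particular order.
The intermediate complexes are not full subcomplexes, which explains
the form of the next definition.

Call a set of curves in $F$ {\em bounded} if its part in each
component $Y$ has finite $d_Y$--diameter.  A subcomplex
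$K \subset \calC(F)$ is {\em large} if, for every simplex $\rho$ of
$K$ (the empty one included), there is a bounded set $B$ of curves in
$F_\rho$ so that
\[
\rho \cup \nu \in K \quad \text{for every simplex } \nu
\text{ of } \calC(F_\rho) \setminus B.
\]
The intersection of two large subcomplexes is large.  If $K$ is large
then the link of $\rho$ in $K$ is large in $\calC(F_\rho)$.

Fix a component $Y$ of $F$ and a curve $\omega$ in $Y$.  Balls
$B(\omega,r)$ are taken in the metric $d_Y$, and $B(\omega,-1)$ is
empty.  Suppose that $\zeta(Y) \geq 2$, that $r \geq 0$, and that
$\rho$ is a simplex of $\calC(F) \setminus B(\omega,r)$ containing a
curve of $Y$.  Let $\beta$ be a curve of $F_\rho$ lying in a component
$X \subset Y$.  We say that $\beta$ is {\em remote} for $\rho$ if
either $\omega$ does not cut $X$, or $d_X(\omega,\beta) > M(r+1)$.
The curves in $Y$ that are not remote form a bounded set in $F_\rho$.

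\begin{lemma}
\label{Lem:Remote}
If $\beta \subset X$ is remote, then $\beta$ crosses every curve of
$B(\omega,r)$ that cuts $X$.  In particular
$\beta \notin B(\omega,r)$.
\end{lemma}

\begin{proof}
Suppose that $\gamma \in B(\omega,r)$ cuts $X$ and does not cross
$\beta$.  Take a geodesic from $\omega$ to $\gamma$.  Its vertices,
other than $\gamma$, lie in $B(\omega,r-1)$.  So they cross every
curve of $\rho$ in $Y$, and hence they cut $X$.  Appending $\beta$, we
get a path of length at most $r+1$ all of whose vertices cut $X$.  So
$\omega$ cuts $X$ and, by Lemma~\ref{Lem:Lipschitz},
$d_X(\omega,\beta) \leq M(r+1)$.  This is a contradiction.
\end{proof}

\begin{corollary}
\label{Cor:BallLarge}
For any component $Y$, any curve $\omega$ in $Y$, and any $r$, the
complex $\calC(F) \setminus B(\omega,r)$ is large.
\end{corollary}

\begin{proof}
We may assume that $r \geq 0$.  Let $\rho$ be a simplex of this
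complex.  If $\rho$ has no curve in $Y$, take $B = B(\omega,r)$.
Otherwise, if $\zeta(Y) = 1$ then no curve of $F_\rho$ lies in $Y$,
and if $\zeta(Y) \geq 2$ then Lemma~\ref{Lem:Remote} applies.
\end{proof}

\begin{proposition}
\label{Prop:Filter}
Let $K \subset \calC(F)$ be large, let $r \geq -1$, and put
$K_r = K \setminus B(\omega,r)$.  There are subcomplexes
\[
K_{r+1} = L_0 \subset L_1 \subset \cdots \subset L_N = K_r,
\]
with $N$ bounded in terms of $\zeta(F)$, so that each $L_i$ is
obtained from $L_{i-1}$ by attaching a family of joins
$\sigma * G_\sigma$ along $\bdy\sigma * G_\sigma$.  Here $\sigma$ is a
non-empty simplex, $G_\sigma$ is a large subcomplex of
$\calC(F_\sigma)$, and distinct joins meet only inside $L_{i-1}$.
\end{proposition}

\begin{proof}
By Corollary~\ref{Cor:BallLarge} the complex $K_r$ is large.  If
$r = -1$ or $\zeta(Y) = 1$, then no two of the vertices to be deleted
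are adjacent.  In that case take $N = 1$, let $\sigma$ range over
these vertices, and let $G_\sigma$ be the link of $\sigma$ in $K_r$.
From now on assume that $r \geq 0$ and $\zeta(Y) \geq 2$.

Let $\rho$ be a simplex of $K_r$.  A {\em piece} of $\rho$ is either a
curve of $\rho$ lying in $Y$, or a component of $Y \setminus \rho'$
for some $\rho' \subset \rho$.  A piece of the first kind has
complexity $-1$ and is its own frontier.  The complexity of a piece of
the second kind is the largest number of disjoint curves it contains.
The frontier of a piece is a subset of $\rho$.  A piece of $\rho$ is a
piece of a face of $\rho$ exactly when that face contains its
frontier.

Call a piece {\em dead} if it is disjoint from some curve of
$B(\omega,r)$.  The piece $Y$ is not dead, so dead pieces have
non-empty frontier.  The frontier curves of a dead piece are dead,
since no curve of $\rho$ belongs to $B(\omega,r)$.  Thus $\rho$ lies
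in $K_{r+1}$ exactly when it has no dead pieces.

Let $K^h$ be the subcomplex of $K_r$ consisting of the simplices that
have no dead piece of complexity greater than $h$.  Then
$K^{-2} = K_{r+1}$ and $K^{\zeta(Y)} = K_r$.  Fix $h$ with
$-1 \leq h \leq \zeta(Y)$.  For $\rho \in K^h$, let
$\bad(\rho) \subset \rho$ be the union of the frontiers of its dead
pieces of complexity exactly $h$.  The function $\bad$ preserves
inclusions, and $\bad(\bad(\rho)) = \bad(\rho)$.  So
\[
K^{h,j} = \{ \rho \in K^h : |\bad(\rho)| \leq j \}
\]
is a subcomplex, with $K^{h,0} = K^{h-1}$ and $K^{h,\zeta(Y)} = K^h$.
These subcomplexes, in lexicographic order, are the $L_i$.

Suppose that $\sigma \in K^h$ has $\bad(\sigma) = \sigma$ and
$|\sigma| = j \geq 1$.  Define
\[
G_\sigma = \{ \tau \in \calC(F_\sigma) : \sigma \cup \tau \in K^h
\text{ and } \bad(\sigma \cup \tau) = \sigma \}.
\]
This is a subcomplex.  Every simplex of $K^{h,j}$ that is not in
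$K^{h,j-1}$ has the form $\sigma \cup \tau$, with $\tau \in G_\sigma$,
for a unique such $\sigma$.  If $\sigma'$ is a proper face of $\sigma$
then $\bad(\sigma' \cup \tau) \subset \sigma'$.  So
$\sigma * G_\sigma$ meets $K^{h,j-1}$ in exactly
$\bdy\sigma * G_\sigma$.  It remains to show that $G_\sigma$ is large.

\begin{claim}
Suppose that $\rho \in K^h$ contains a curve of $Y$.  Let $\nu$ be a
simplex of $\calC(F_\rho)$ whose curves in $Y$ are remote for $\rho$,
and suppose that $\rho \cup \nu \in K_r$.  Then
$\rho \cup \nu \in K^h$ and $\bad(\rho \cup \nu) = \bad(\rho)$.
\end{claim}

Let $W$ be a dead piece of $\rho \cup \nu$ that is not a piece of
$\rho$.  We must show that $\zeta(W) < h$.  Choose
$\gamma \in B(\omega,r)$ disjoint from $W$.  At least one curve of
$\nu$ lies in the frontier of $W$.  For each such curve $\beta$, let
$X_\beta$ be the component of $Y \setminus \rho$ containing it.  Since
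$\gamma$ does not cross $\beta$, Lemma~\ref{Lem:Remote} says that
$\gamma$ is disjoint from $X_\beta$.  Put
\[
\widehat W = W \cup \bigcup_\beta X_\beta.
\]
This set is open, connected, and disjoint from $\gamma$.  Its frontier
lies in $\rho$, and each curve of $\rho$ is either contained in it or
disjoint from it.  So $\widehat W$ is a dead piece of $\rho$, and
$\zeta(\widehat W) \leq h$.  If $W$ is a curve then
$\zeta(W) < \zeta(\widehat W)$ trivially.  If not, then a pants
decomposition of $W$ together with one of the curves $\beta$ is a set
of disjoint curves in $\widehat W$.  So again
$\zeta(W) < \zeta(\widehat W)$.  This proves the claim.

Now take $\tau \in G_\sigma$ and put $\rho = \sigma \cup \tau$.  Let
$B$ be the union of two bounded sets in $F_\rho$: the one provided by
the largeness of $K_r$, and the set of curves in $Y$ that are not
remote.  By the claim, $\tau \cup \nu \in G_\sigma$ for every simplex
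$\nu$ of $\calC(F_\rho) \setminus B$.  So $G_\sigma$ is large.
\end{proof}

\begin{remark}
\label{Rem:Uniform}
Suppose that $F = S$, that $K = \calC(S)$, and that $r \geq 0$.  Let
$\rho$ be a non-empty simplex of $L_i$ and let $\nu$ be a simplex of
curves remote for $\rho$.  Then Lemma~\ref{Lem:Remote} and the claim
show that $\rho \cup \nu \in L_i$.  We use this in
Section~\ref{Sec:Applications}.
\end{remark}

\section{Filling spheres near their hulls}

The second tool is a metric version of Harer's theorem.  In this
section $m = m(S)$.  The {\em hull} of a subset of $\calC(S)$ is the
union of the geodesics joining pairs of its points.

\begin{proposition}
\label{Prop:Hull}
For $0 \leq k \leq m-1$, every map $\phi \from S^k \to \calC(S)$
extends to a map of the ball $D^{k+1}$ whose image lies within
distance $c$ of the hull of $\phi(S^k)$.
\end{proposition}

The proof uses the well-known relation between $\calC(S)$ and the thin
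part of Teichm\"uller space; see~\cite{Ivanov}.  Let $\calT$ be the
Teichm\"uller space of finite-area hyperbolic metrics on the interior
of $S$.  For $z \in \calT$, let $\ell_\alpha(z)$ be the length of the
curve $\alpha$, let $\sys(z)$ be the least such length, and let
$\Pi(z)$ be the set of curves realizing it.  Only finitely many curves
arise in this way over a compact subset of $\calT$.  Masur and
Minsky~\cite[Theorems~2.3 and~2.6]{MM99} show that $\Pi$ sends
Teichm\"uller geodesics to uniform unparametrized quasi-geodesics.  In
particular, the image of a Teichm\"uller segment lies within distance
$c$ of a geodesic joining the images of its endpoints.

\begin{proof}[Proof of Proposition~\ref{Prop:Hull}]
Choose $\epsilon > 0$ so that curves of length less than $\epsilon$
never cross.  Let $\Gamma$ be a torsion-free subgroup of finite index
in the mapping class group; it acts freely on $\calT$.  Triangulate
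the manifold $\calT/\Gamma$ so that every simplex lies in
$\{\sys < \epsilon\}$ or in $\{\sys > \epsilon/2\}$, and lift the
triangulation to $\calT$.  Let $\calT'$ be the union of the simplices
lying in $\{\sys < \epsilon\}$.  It contains $\{\sys < \epsilon/2\}$.
By Mumford's compactness theorem, only finitely many $\Gamma$--orbits
of simplices are not in $\calT'$.  So $\Pi$ has uniformly bounded
diameter on those simplices.

Define $q \from \calT' \to \calC(S)$ by letting the barycentric
coordinates of $q(z)$ be proportional to the numbers
$\max\{\epsilon - \ell_\alpha(z), 0\}$.  This map is continuous and
equivariant.  Since $\calC(S)$ is $(m-1)$--connected, we can extend
$q$ equivariantly over $\calT' \cup \calT^{(m)}$, one orbit of
simplices at a time.  There are finitely many orbits to treat, so
$q(z)$ lies within distance $c$ of $\Pi(z)$ wherever it is defined.

Next we build a map $p \from \calC(S) \to \calT'$.  For a non-empty
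simplex $\sigma$, let $\calT_\sigma$ be the set where all curves of
$\sigma$ have length less than $\epsilon/2$.  Fenchel--Nielsen
coordinates show that $\calT_\sigma$ is contractible.  By induction on
the skeleta of the barycentric subdivision, we can choose $p$ to send
each chain $\sigma_0 \subset \cdots \subset \sigma_j$ into
$\calT_{\sigma_0}$.  Both $q \circ p$ and the identity send this chain
into the closed star of $\sigma_0$.  These stars are contractible and
shrink as $\sigma_0$ grows.  So, by the same induction, $q \circ p$ is
homotopic to the identity by a homotopy whose tracks lie in stars.
Also $\Pi(p(x))$ is within distance two of $x$.

Now cone the map $p \circ \phi$ to one point of its image, using
Teichm\"uller geodesics.  This gives a continuous extension
$f \from D^{k+1} \to \calT$.  By the theorem of Masur and Minsky, and
hyperbolicity, $\Pi \circ f$ stays within distance $c$ of the hull of
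$\phi(S^k)$.  Since $k+1 \leq m$, we may push $f$ out of the interiors
of the simplices that have dimension greater than $m$ and are not in
$\calT'$.  This does not change $f$ on $S^k$.  A point that moves
stays in one closed simplex not belonging to $\calT'$, so
$\Pi \circ f$ changes by at most $c$.  The map $q \circ f$ is now
defined and extends $q \circ p \circ \phi$.  Adding the homotopy from
$q \circ p \circ \phi$ to $\phi$ as a collar finishes the proof.
\end{proof}

By (G1) and (G2), the extension has the following property.  For any
$\xi \in \bdy\calC(S)$,
\begin{equation}
\label{Eqn:Shadow}
(\phi(x) \cdot \xi) \geq R \text{ on } S^k
\quad \text{implies} \quad
(\phi(x) \cdot \xi) \geq R - c \text{ on } D^{k+1}.
\end{equation}

\begin{corollary}
\label{Cor:Approx}
Let $P$ be a finite simplicial complex of dimension at most $m$, and
let $P_0$ be a subcomplex, possibly empty.  Suppose that
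$\Phi \from P \to \bdy\calC(S)$ and $\phi \from P_0 \to \calC(S)$
satisfy $(\phi(x) \cdot \Phi(x)) \geq R$ on $P_0$.  Then $\phi$
extends over $P$ with $(\phi(x) \cdot \Phi(x)) \geq R - c$ everywhere.
\end{corollary}

\begin{proof}
Subdivide $P$ so that $(\Phi(x) \cdot \Phi(y)) \geq R$ whenever $x$
and $y$ lie in a common simplex.  Send each vertex $v \notin P_0$ to a
curve with $(\phi(v) \cdot \Phi(v)) \geq R$.  Extend over the other
simplices, in order of dimension, using Proposition~\ref{Prop:Hull}.
By (G1) and~\eqref{Eqn:Shadow}, each dimension costs a constant.
\end{proof}

\section{Proving the main theorem}

We first combine the two tools to bound the connectivity from below.

\begin{theorem}
\label{Thm:Large}
Every large subcomplex $K \subset \calC(F)$ is $(m(F)-1)$--connected.
\end{theorem}

\begin{proof}
Induct on $\zeta(F)$, and write $m = m(F)$.  Components that are pairs
of pants may be discarded.  If $\zeta(F) = 0$ there is nothing to
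prove.  The metric $d_Y$ is unbounded on every remaining component, so
otherwise $K$ is non-empty.  This settles the case $\zeta(F) = 1$,
where $m = 0$.  Suppose that $\zeta(F) \geq 2$, so that $m \geq 1$.
Let $\phi \from S^k \to K$ be a map, with $0 \leq k \leq m-1$.  We may
assume that it lands in the $(m-1)$--skeleton.

\smallskip\noindent{\bf Pushing outward.}
Fix a component $Y$, a curve $\omega$ in $Y$, and $r \geq -1$.
Consider one of the joins $\sigma * G_\sigma$ of
Proposition~\ref{Prop:Filter}, and put $j = |\sigma|$.  By induction
and Lemma~\ref{Lem:Count}, the complex $G_\sigma$ is
$(m-j-1)$--connected.  Since $\bdy\sigma$ is a $(j-2)$--sphere, the
join $\bdy\sigma * G_\sigma$ is $(m-2)$--connected.  Since
$\sigma * G_\sigma$ is contractible, the pair
$(\sigma * G_\sigma, \bdy\sigma * G_\sigma)$ is $(m-1)$--connected.
Apply the compression lemma~\cite[Lemma~4.6]{Hatcher} and cellular
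approximation in each join separately.  We obtain a retraction
\begin{equation}
\label{Eqn:Retract}
u \from L_i^{(m-1)} \to L_{i-1}^{(m-1)}
\end{equation}
that is homotopic in $L_i$ to the inclusion, and that sends the
$(m-1)$--skeleton of each $\sigma * G_\sigma$ into
$\bdy\sigma * G_\sigma$.  Composing these retractions, we get maps
$\phi_r \from S^k \to K_r$ for all $r \geq 0$.  Each is homotopic to
$\phi$ in $K$.

\smallskip\noindent{\bf The disconnected case.}
Suppose that $F$ has several components.  Choose a curve $\omega_Y$ in
each.  Since $K$ is large, for some $r$ it contains the join $J$ of
the complexes $\calC(Y) \setminus B(\omega_Y,r)$.  Push $\phi$ outward
in each component in turn.  This is allowed, because deleting a ball
from a large complex leaves a large complex.  So $\phi$ is homotopic
in $K$ to a map into $J$.  By Corollary~\ref{Cor:BallLarge} and
induction, the factor of $J$ coming from $Y$ is $(m(Y)-1)$--connected.
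Thus $J$ is $(m-1)$--connected and $\phi$ is null-homotopic.

\smallskip\noindent{\bf The connected case.}
Suppose that $F = S$.  Each join $\sigma * G_\sigma$ has diameter at
most two, so $d_S(\phi_r(x), \phi_{r+1}(x)) \leq 2N$.  Both points lie
outside $B(\omega,r)$, so
$(\phi_r(x) \cdot \phi_{r+1}(x)) \geq r - N$.  Lemma~\ref{Lem:Limit}
gives a map $\phi_\infty \from S^k \to \bdy\calC(S)$ with
$(\phi_r(x) \cdot \phi_\infty(x)) \geq r-c$.  By
Theorem~\ref{Thm:Gabai}, it extends to a map
$\Phi \from D^{k+1} \to \bdy\calC(S)$.

By Corollary~\ref{Cor:Approx}, the map $\phi_r$ extends over $D^{k+1}$
with $(\phi_r(x) \cdot \Phi(x)) \geq r-c$ everywhere.  By (G1), every
point of this disk is at distance at least $r-c$ from $\omega$.  Since
$K$ is large, it contains $\calC(S) \setminus B(\omega,R)$ for some
$R$.  So for large $r$ the disk lies in $K$, and $\phi$ is
null-homotopic in $K$.
\end{proof}

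The bound from above holds for all full subcomplexes.

\begin{lemma}
\label{Lem:Upper}
If $U$ is a full subcomplex of $\calC(F)$, then
$\widetilde H^i(U;A) = 0$ for every $i > m(F)$ and every abelian group
$A$.
\end{lemma}

\begin{proof}
Induct on $\zeta(F)$.  If $\zeta(F) = 0$ then $U$ is empty and
$m(F) = -1$, so the statement holds.  In general, list the vertices
not in $U$ as $v_1, v_2, \ldots$, and let $U_j$ be the full subcomplex
spanned by $U$ and $v_1, \ldots, v_j$.  Then $U_j$ is obtained from
$U_{j-1}$ by coning off a full subcomplex $\Lambda_j$ of
$\calC(F_{v_j})$.  Lemma~\ref{Lem:Count} gives
$m(F_{v_j}) \leq m(F) < i$, so $\widetilde H^i(\Lambda_j;A) = 0$ by
induction.  Hence every simplicial $i$--cocycle on $U_{j-1}$ extends
to a cocycle on $U_j$.  It follows that every $i$--cocycle on $U$
extends to a cocycle on $\calC(F)$.  There it is a coboundary, since
Theorem~\ref{Thm:Harer} makes $\calC(F)$ a wedge of $m(F)$--spheres.
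\end{proof}

\begin{theorem}
\label{Thm:Main}
Suppose that $\zeta(S) \geq 2$.  For every curve $\omega$ and every
integer $r \geq 0$, the complex $\calC(S) \setminus B(\omega,r)$ is
homotopy equivalent to a wedge of countably infinitely many spheres of
dimension $m(S)$.
\end{theorem}

\begin{proof}
Write $U = \calC(S) \setminus B(\omega,r)$ and $m = m(S)$.  By
Corollary~\ref{Cor:BallLarge} and Theorem~\ref{Thm:Large}, the complex
$U$ is $(m-1)$--connected.  By Lemma~\ref{Lem:Upper} and the universal
coefficient theorem, $H_i(U) = 0$ for $i > m$ and
$\operatorname{Ext}(H_m(U),A) = 0$ for every $A$.  So $H_m(U)$ is
projective, and hence free abelian.  It is countable because $U$ is.

By Theorem~\ref{Thm:Harer}, for any $n$ there are $n$ cycles that are
independent in $H_m(\calC(S))$.  They lie in a finite subcomplex.  The
orbits of the mapping class group are unbounded, so some mapping class
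carries this subcomplex into $U$.  The translated cycles are
independent in $H_m(\calC(S))$, and so also in $H_m(U)$.  Thus
$H_m(U)$ has infinite rank.

If $m = 1$ then $\zeta(S) = 2$.  So $U$ is a connected graph and we
are done.  If $m \geq 2$, the Hurewicz theorem realizes a basis of
$H_m(U)$ by spheres.  The resulting map from a wedge of spheres to $U$
is a homology isomorphism between simply connected complexes.  By
Whitehead's theorem it is a homotopy equivalence.
\end{proof}

\begin{remark}
The same proof applies to the complement of any finite union of balls.
It cannot apply to all bounded sets: deleting the sphere of radius one
about $\omega$ disconnects $\calC(S)$.
\end{remark}

\section{Shells and the boundary}
\label{Sec:Applications}

In this section $m = m(S)$ and
$\calC_r = \calC(S) \setminus B(\omega,r)$.

\begin{theorem}
\label{Thm:Shell}
There is a constant $Q = Q(S)$ so that, for all $0 \leq r \leq s$ and
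$k \leq m(S)-1$, every map of a $k$--sphere into $\calC[r,s]$ is
null-homotopic in $\calC[r,s+Q]$.
\end{theorem}

\begin{proof}
Given an integer $t \geq 0$, we define a map
$w \from \calC(S)^{(m)} \to \calC(S)$.  On the simplices of
$\calC[0,t]$ it is the identity.  It sends a vertex
$\alpha \notin B(\omega,t)$ to the vertex at distance $t$ from
$\omega$ on some geodesic from $\omega$ to $\alpha$.  By
hyperbolicity, adjacent vertices have images at distance at most $c$.
Extend $w$ over the remaining simplices, in order of dimension, using
Proposition~\ref{Prop:Hull}.  Then the image of each simplex lies in a
subcomplex of diameter at most an integer $c_1$, which is independent
of $t$ and $\omega$.  In particular, the simplices not in
$\calC[0,t]$ are sent into $\calC[t-c_1, t+c_1]$.

Take $t = s + c_1$, and consider a cellular map of $S^k$ into
$\calC[r,s]$.  By Theorem~\ref{Thm:Large}, it bounds a disk in the
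$m$--skeleton of $\calC_{r-1}$.  Composing with $w$ fixes the sphere
and moves the disk into $\calC[r, s+2c_1]$.
\end{proof}

For the boundary we must push $m$--dimensional disks outward.  This is
one dimension more than~\eqref{Eqn:Retract} provides.

\begin{lemma}
\label{Lem:Top}
For each $r \geq 1$ there is a retraction
$u_r \from \calC_r^{(m)} \to \calC_{r+1}^{(m)}$ with
$(x \cdot u_r(x)) \geq r - c$ for all $x$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{Prop:Filter} with $K = \calC(S)$.  Since $N$ is
bounded, by (G1) it suffices to find such a retraction
$L_i^{(m)} \to L_{i-1}^{(m)}$ for each $i$.  On the $(m-1)$--skeleton
use the map $u$ of~\eqref{Eqn:Retract}, which moves points a distance
at most two.  Let $e$ be an $m$--simplex of $\sigma * G_\sigma$ that
is not in $L_{i-1}$.  Then $u(\bdy e) \subset \bdy\sigma * G_\sigma$.
Choose a curve $\beta \in \sigma$ and let $T$ be the Dehn twist about
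$\beta$.  As $r \geq 1$, the curve $\omega$ crosses $\beta$.  Define
\[
L' = \{ \rho \in \calC(S) : T^n \rho \in L_{i-1}
\text{ for all sufficiently large } n \}.
\]
Since $T$ fixes the star of $\beta$ pointwise, $L'$ contains
$\bdy\sigma * G_\sigma$.

We check that $L'$ is large.  If
$d_S(\alpha,\beta) > d_S(\omega,\beta) + r + 1$, then $T^n\alpha$ lies
in $\calC_{r+1} \subset L_{i-1}$ for all $n$.  This deals with the
empty simplex.  Now let $\rho \in L'$ be non-empty, and let $X$ be a
component of $S_\rho$ with $\zeta(X) \geq 1$.  For large $n$ we have
$T^n\rho \in \calC_r$, so $T^{-n}\omega$ crosses the curves of $\rho$
and cuts $X$.  The projections $\pi_X(T^{-n}\omega)$, for large $n$,
lie in a bounded set.  To see this there are two cases.
\begin{itemize}
\item If $\beta$ does not cross $\bdy X$, then $T$ preserves $X$.  It
acts on the curves of $X$ as an isometry that either is trivial or
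fixes $\beta$.  So its orbits are bounded.
\item If $\beta$ crosses $\bdy X$, then for large $n$ the curve
$T^{-n}\omega$ runs closely parallel to $\beta$ for several full
turns.  So it meets $X$ in an arc parallel to an arc of
$\beta \cap X$, and $\pi_X(T^{-n}\omega)$ meets $\pi_X(\beta)$.
\end{itemize}
Now $d_{T^n X}(\omega, T^n\alpha) = d_X(T^{-n}\omega, \alpha)$.  So,
for all curves $\alpha$ of $S_\rho$ outside a bounded set, $T^n\alpha$
is remote for $T^n\rho$ once $n$ is large.  By
Remark~\ref{Rem:Uniform}, the complex $L'$ is large.

By Theorem~\ref{Thm:Large}, the map $u|\bdy e$ extends to a map $f$
from $e$ into a finite subcomplex $P$ of the $m$--skeleton of $L'$.
For large $n$, the map $T^n \circ f$ lands in $L_{i-1}$, and it still
extends $u|\bdy e$.  We take $u|e = T^n \circ f$, with $n$ large
enough for the following argument.

Let $\alpha$ be a vertex of $P$.  We claim that any geodesic from
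$\omega$ to $T^n\alpha$ has a vertex within distance one of $\beta$.
This is clear if $\alpha$ does not cross $\beta$.  If it does, then
$d_\beta(\omega, T^n\alpha)$ tends to infinity, while
$d_S(\omega, T^n\alpha) \leq d_S(\omega,\beta) + d_S(\beta,\alpha)$ is
bounded.  So, for large $n$, Lemma~\ref{Lem:Lipschitz} forces some
vertex of the geodesic not to cross $\beta$.  This proves the claim.
It follows that
$(T^n\alpha \cdot \beta) \geq d_S(\omega,\beta) - 1 \geq r$.  Every
$x \in e$ is within distance one of $\beta$, so also
$(x \cdot \beta) \geq r$.  Now (G1) gives $(x \cdot u(x)) \geq r-c$.
\end{proof}

\begin{theorem}
\label{Thm:Linear}
The Gromov boundary $\bdy\calC(S)$, with any visual metric, is
linearly $(m(S)-1)$--connected.
\end{theorem}

\begin{proof}
Let $\psi \from S^k \to \bdy\calC(S)$ be a non-constant map with
$k \leq m-1$.  Let $R$ be the infimum of the products
$(\psi(x) \cdot \psi(y))$, and fix a point $\xi$ in the image of
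$\psi$.  By the definition of a visual metric, it suffices to extend
$\psi$ over $D^{k+1}$ with $(\psi(x) \cdot \xi) \geq R-c$.  If $R$ is
less than a constant then any extension will do, and
Theorem~\ref{Thm:Gabai} supplies one.  So assume that $R$ is large.

Fix $R' > R$.  Corollary~\ref{Cor:Approx}, with $P_0$ empty, gives a
map $f \from S^k \to \calC(S)$ with $(f(x) \cdot \psi(x)) \geq R'-c$.
By~\eqref{Eqn:Shadow}, it extends over $D^{k+1}$ with
$(f(x) \cdot \xi) \geq R-c$.  We may assume that $f$ is cellular.  So
its image lies in $\calC_r^{(m)}$ for some $r \geq \max\{1, R-c\}$.
Put $f_r = f$, and put $f_{t+1} = u_t \circ f_t$ for $t \geq r$.
Lemmas~\ref{Lem:Top} and~\ref{Lem:Limit} give a map
$f_\infty \from D^{k+1} \to \bdy\calC(S)$ with
$(f_t(x) \cdot f_\infty(x)) \geq t-c$.  Taking $t = r$ shows that
$(f_\infty(x) \cdot \xi) \geq R-c$.

The maps $u_t$ are retractions, so $f_t = f$ on $S^k$ as long as
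$t \leq R'-c$.  Hence $(f_\infty(x) \cdot \psi(x)) \geq R'-c$ on
$S^k$.  Thus, by taking $R'$ large, we can make $f_\infty|S^k$ as
close as we like to $\psi$.  The boundary is locally $k$--connected,
by Theorem~\ref{Thm:Gabai}.  In such a space, any map of $S^k$
sufficiently close to $\psi$ is homotopic to $\psi$ by a homotopy
whose tracks are as small as we please~\cite[Chapter~V]{Hu}.
Attaching such a homotopy to $f_\infty$ as a collar gives the required
extension.
\end{proof}

\end{document}
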